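\documentclass[11pt,reqno]{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\B}{\mathfrak B}
\newcommand{\Lie}{\mathfrak L}
\newcommand{\X}{\mathscr X}
\newcommand{\PG}{\mathcal G}
\newcommand{\Fat}{\mathscr F}
\newcommand{\Jul}{\mathscr J}
\newcommand{\Mod}{\mathsf{Mod}(S)}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Ad}{\mathsf{Ad}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\tr}{\mathsf{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
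\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\title[Hamiltonian flows as limits of mapping classes]{Hamiltonian flows as limits of mapping classes on character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a closed oriented surface of genus at least three and let $G$ be a real or complex simple Lie group. We prove that the $G$-character variety of $S$ contains a non-empty open set on which every local symplectomorphism is a limit of mapping classes. This applies in particular to the Hamiltonian flows of all invariant multi-functions, and it shows that the mapping class group acts ergodically and minimally on that set. For compact simply connected $G$ the set has full measure, and we deduce Goldman's conjecture on invariant differential forms. For $G=\SL(2,\C)$ its closure is the whole Julia set of the action, that is, the closure of the set of characters with a non-loxodromic simple closed curve.
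\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Goldman's symplectic form \cite{Gol84} on the character variety of a closed surface $S$ has two very different sources of symmetries. Every smooth function generates a Hamiltonian flow, and these flows make up an infinite dimensional pseudogroup. The mapping class group $\Mod$ also preserves the form, but it is countable and acts by algebraic automorphisms.

On Teichm\"uller space there are classical relations between the two. By work of Wolpert \cite{Wol83}, a Dehn twist is the time one map of a Hamiltonian flow, and Farre \cite{Far23} proved the same for pseudo-Anosov classes. For general Lie groups, Goldman \cite{Gol86} identified the flows of invariant functions of a simple closed curve as generalized twist flows. Camacho-Cadena, Farre and Wienhard \cite{CFW24} considered the much larger class of functions
\[
f_{\underline\alpha}([\rho])=f(\rho(\alpha_1),\dots,\rho(\alpha_k)),\qquad \underline\alpha\in\pi_1(S)^k,
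\]
induced by conjugation invariant \emph{multi-functions} $f$ on $G^k$. They showed that the flow of $f_{\underline\alpha}$ leaves the representation unchanged, up to conjugation, on each piece of the complement of a subsurface supporting $\underline\alpha$. A mapping class supported on that subsurface does the same.

For dynamics one needs a relation in the opposite direction: one wants to recover flows from mapping classes. When $G$ is compact, a typical orbit of a Dehn twist is dense in an orbit of the corresponding twist flows. This is the starting point of the ergodicity theorems of Goldman \cite{Gol97} and Pickrell--Xia \cite{PX02}. It is only a statement about individual orbits, since the powers of a twist do not converge as maps. When $G$ is complex, even this recurrence fails almost everywhere.

In this article we show that, for every simple group $G$, there is an open set of characters on which mapping classes approximate \emph{all} Hamiltonian flows, as maps and with all derivatives.

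\subsection{Approximating Hamiltonian flows}
Throughout, $S$ is a closed oriented surface of genus $g\geq3$ and $\pi=\pi_1(S)$. Let $G_\C$ be a connected complex simple algebraic group. We let $G$ be either $G_\C$ itself (the \emph{complex case}, $\K=\C$) or the connected subgroup associated to a real form of its Lie algebra (the \emph{real case}, $\K=\R$). We write $\X=\X(\pi,G)$ for the smooth part of the character variety, see Section \ref{sec:prelim}. Functions and symplectomorphisms are understood to be smooth in the real case and holomorphic in the complex case.

\begin{thmA}[Theorem \ref{thm:main}]\label{A}
There is a non-empty $\Mod$-invariant open set $\Omega\subset\X$ with the following property. For all $x,y\in\Omega$ and every germ of a symplectomorphism $F\colon(\X,x)\to(\X,y)$, there is a sequence of mapping classes which converges to $F$ in the $C^\infty$ topology on a neighborhood of $x$.
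\end{thmA}

For instance, let $\Phi^t$ be the Hamiltonian flow of an invariant multi-function, such as the trace of a self-intersecting curve or of a web. Then $\Phi^t$ is a limit of mapping classes near every point $x\in\Omega$ with $\Phi^t(x)\in\Omega$. One cannot take $\Omega=\X$ in general, because $\Mod$ acts properly on Hitchin components \cite{Lab08} and on quasi-Fuchsian space.

The closest earlier results concern the cubic surfaces which arise as relative $\SL(2,\C)$-character varieties of the four-holed sphere and the one-holed torus. Cantat and Loray \cite{CL09} proved that, apart from one exceptional surface, the action is Zariski dense in the symplectic pseudogroup in the sense of Malgrange. Rebelo and Roeder \cite{RR21} found, for an open set of parameters, non-trivial mapping classes converging to the identity on an open set.

\subsection{Ergodicity and invariant forms}
Theorem \ref{A} takes the place of the recurrence of Dehn twists.

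\begin{corA}[Corollary \ref{cor:ergodic}]\label{B}
The action of $\Mod$ on $\Omega$ is ergodic for the symplectic measure, and every orbit in $\Omega$ is dense in $\Omega$.
\end{corA}

For $\mathsf{PSL}(2,\R)$, elliptic simple closed curves occur on open sets of characters, and March\'e and Wolff \cite{MW16} used them to prove ergodicity on such sets. See \cite{BFS26,Lin26,Wan26} for recent work on this group and \cite{CMS26} for a survey. For free groups, Gelander and Minsky \cite{GM13} proved ergodicity on the open set of redundant representations. For closed surfaces we know of no earlier example of an open set with ergodic action when $G$ is a complex simple group.

In the compact case we obtain, for simple simply connected groups, the statements conjectured by Goldman and by Andersen in \cite[Conjectures 2.2 and 2.3]{Gol06}.

\begin{corA}[Corollary \ref{cor:compact}]\label{C}
If $G$ is compact and simply connected, then $\Omega$ has full measure. Every $\Mod$-invariant measurable differential form on $\X$ is a polynomial in the symplectic form, and every differential operator commuting with $\Mod$ is a scalar.
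\end{corA}

\subsection{The dynamical decomposition for \texorpdfstring{$\SL(2,\C)$}{SL(2,C)}}
For $G=\SL(2,\C)$, the conjectural picture, due to Goldman, is that $\Mod$ acts ergodically on the complement of quasi-Fuchsian space; see \cite{Gol06,Can15}. Souto and Storm \cite{SS06} showed that an invariant open set meeting the boundary of quasi-Fuchsian space carries no non-constant invariant meromorphic function.

Define the \emph{Fatou set} $\Fat\subset\X$ to be the largest open set on which the traces of simple closed curves form a normal family, and the \emph{Julia set} $\Jul$ to be its complement. Although $\Omega$ is constructed near the trivial representation, it spreads through all of $\Jul$.

\begin{thmA}[Theorem \ref{thm:julia}]\label{D}
Let $G=\SL(2,\C)$.
\begin{enumerate}
\item The Julia set is the closure of the set of characters which send some essential simple closed curve to a non-loxodromic element.
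\item The Julia set is the closure of $\Omega$. In particular, $\Mod$ acts ergodically and minimally on a dense subset of $\Jul$ which is open in $\X$.
\item The Fatou set carries an invariant real analytic function which is nowhere locally constant. In particular, no orbit in $\Fat$ is somewhere dense.
\end{enumerate}
\end{thmA}

Goldman asked for a character whose orbit accumulates both at unitary characters and on the closure of quasi-Fuchsian space \cite{Gol06}. Cantat \cite{Can09} constructed such characters for the punctured torus. For closed surfaces we find an open set of them.

\begin{corA}[Corollary \ref{cor:orbit}]\label{E}
For $G=\SL(2,\C)$, the orbit closure of every point of $\Omega$ contains all irreducible unitary characters and the entire boundary of quasi-Fuchsian space.
\end{corA}

The Fatou--Julia point of view, and the use of Montel's theorem together with Dehn twists, come from \cite{RR21}. That paper proves for the cubic surfaces that the Julia set contains a dense orbit, and that it has interior for certain parameters.

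We do not prove Goldman's conjecture in full. By Theorem \ref{D} and Corollary \ref{E}, for $\SL(2,\C)$ and $g\ge3$ it is equivalent to the two assertions that $\Fat$ is quasi-Fuchsian space and that the nowhere dense set $\Jul\smallsetminus\Omega$ has measure zero.

\subsection{A density criterion}
The proof of Theorem \ref{A} has an algebraic and an analytic part. Near the trivial representation the character variety looks like a quadratic cone \cite{GM88}. After rescaling, elements of the Torelli group become infinitesimal Hamiltonian motions of this cone, with cubic Hamiltonians given by the Johnson homomorphism. This way of viewing the Johnson homomorphism is known \cite{Kon93,KK14}, and expansions at the trivial representation were used for ergodicity by Funar and March\'e \cite{FM13}. We show that at a suitable point the Poisson brackets of these cubics realize every jet.

This gives density only in the scaling limit. The analytic part shows that density is an open condition: a pseudogroup of analytic symplectic maps which approximates finitely many given maps to a given precision is already dense (Theorem \ref{thm:criterion}). For semisimple Lie groups such statements go back to Kuranishi \cite{Kur51}. Our proof adapts the scheme of Solovay and Kitaev \cite{DN06}, in which errors are corrected by commutators. As in work of Ghys \cite{Ghy93}, the loss of domain is controlled by fast convergence. Earlier constructions of flows in the closure of a pseudogroup, such as \cite{LR03}, renormalize by a contraction, and symplectic maps are never contractions.

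\subsection*{Structure of the paper}
Section \ref{sec:prelim} fixes notation for character varieties and pseudogroups. Section \ref{sec:criterion} contains the density criterion and does not involve surfaces. In Section \ref{sec:torelli} we compute the scaling limit of the Torelli group. The two are combined in Section \ref{sec:main} to prove Theorem \ref{A} and Corollaries \ref{B} and \ref{C}. Section \ref{sec:sl2} treats $\SL(2,\C)$.

\section{Preliminaries}\label{sec:prelim}
We recall the symplectic form and introduce the language in which limits of mapping classes will be discussed.

\subsection{The symplectic form}
As in \cite{CFW24}, $\X(\pi,G)$ is the analytic manifold of conjugacy classes of representations whose centralizer is the center of $G$ and whose image lies in no proper parabolic subgroup. It contains every $\rho$ for which $\Ad\rho$ is irreducible on the Lie algebra $\gfr_\C$ of $G_\C$. Its tangent space at $[\rho]$ is $H^1(\pi,\gfr_{\Ad\rho})$, and its dimension over $\K$ is $m=(2g-2)\dim_\K G$.

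Let $\B$ be a non-zero real multiple of the Killing form, and let $\sum_j n_j[\gamma_j|\gamma_j']$ be a cycle in the bar complex representing the fundamental class. Goldman's form \cite{Gol84} is the cup product
\begin{equation}\label{eq:cup}
\omega([u],[v])=\sum_j n_j\,\B\big(u(\gamma_j),\Ad_{\rho(\gamma_j)}v(\gamma_j')\big).
\end{equation}
It is invariant under $\Mod$, and it is holomorphic in the complex case. On any symplectic manifold we write $V_H$ for the Hamiltonian vector field of $H$ and $\Phi^t_H$ for its flow. We have $[V_H,V_{H'}]=\pm V_{\{H,H'\}}$, and sign conventions will play no role.

\subsection{Pseudogroups and limit fields}
Give $\C^m$ coordinates $z=(x_1,y_1,\dots,x_{m/2},y_{m/2})$, the maximum norm, and the form $\omega_{\rm st}=\sum dx_i\wedge dy_i$. Let $D_r$ be the open polydisc of radius $r$ about $0$, and let $\|\cdot\|_r$ be the supremum norm on $D_r$. A holomorphic function or map is \emph{real} if it commutes with complex conjugation.

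By a \emph{pseudogroup} we mean a set of injective real holomorphic symplectic maps between open subsets of $\C^m$ which contains the identity and is stable under composition, inversion and restriction.

\begin{definition}
Let $(\PG_\eps)_{\eps>0}$ be a family of pseudogroups. A holomorphic vector field $V$ on an open set $W\subset\C^m$ is a \emph{limit field} if the following holds. Whenever the flow of $V$ is defined on a compact set $Q\subset W$ up to time $t\in\R$, its time $t$ map is the uniform limit on $Q$, as $\eps\to0$, of maps $h_\eps\in\PG_\eps$. The limit fields of a single pseudogroup are those of the constant family.
\end{definition}

\begin{lemma}\label{lem:euler}
\begin{enumerate}
\item If $h_\eps\in\PG_\eps$ and $t_\eps\to0^+$ are such that $(h_\eps-\id)/t_\eps\to V$ uniformly on compact subsets of $W$, then $V$ is a limit field.
\item The limit fields on $W$ form a real Lie algebra, closed under locally uniform limits.
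\end{enumerate}
\end{lemma}

\begin{proof}
By convergence of Euler's method, $h_\eps^{\lfloor t/t_\eps\rfloor}$ tends to the time $t$ map of $V$. This gives (1). The flow of a sum or a bracket of two fields is a locally uniform limit of compositions of their flows, by the usual product and commutator formulas, and flows depend continuously on the field. Now (2) follows by a diagonal argument.
\end{proof}

\section{A density criterion for symplectic pseudogroups}\label{sec:criterion}
The goal of this section is the following theorem. Polynomials are taken without constant term.

\begin{theorem}\label{thm:criterion}
For every even $m$ there are $\eta>0$ and a finite set $\mathcal K$ of real polynomials on $\C^m$, whose flows keep $\overline{D_2}$ inside $D_3$ for $0\le t\le1$, with the following property. Suppose that a pseudogroup $\PG$ contains, for each $H\in\mathcal K$, a map $h$ defined on $D_2$ with $\|h-\Phi^1_H\|_2\leq\eta$. Then $V_H$ is a limit field of $\PG$ on $D_1$ for every real polynomial $H$.
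\end{theorem}

For a polynomial $H=\sum c_az^a$ put $|H|_r=\sum|c_a|r^{|a|}$. If $r\ge1$ and $\deg H\le k$, then $\|V_H\|_r\le k|H|_r$. We say that $H$ is \emph{realized on $D_r$ with error $e$} if some $h\in\PG$ is defined on $D_r$ and satisfies $\|h-\id-V_H\|_r\leq e$. Consider the property
\begin{quote}
$\mathsf P(r,k,\delta)$: every real polynomial $H$ with $\deg H\leq k$ and $|H|_r\leq\delta^2$ is realized on $D_r$ with error $\delta^3$.
\end{quote}
The theorem rests on the fact that this property improves itself.

\begin{proposition}\label{prop:step}
There is a constant $C_0$, depending only on $m$, such that if $3/2\leq r\leq2$, $k\geq2$ and $e^{-k}\leq\delta\leq k^{-C_0}$, then
\[
\mathsf P(r,k,\delta)\ \Longrightarrow\ \mathsf P\big(r\delta^{1/(3k)},\ \lfloor 3k/2\rfloor,\ \delta^{5/4}\big).
\]
\end{proposition}

We first deduce the theorem from the proposition.

\begin{proof}[Proof of Theorem \ref{thm:criterion} assuming Proposition \ref{prop:step}]
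For a large integer $k_0$, set $r_0=2$ and $\delta_0=e^{-\sqrt{k_0}}$, and define
\[
k_{j+1}=\lfloor3k_j/2\rfloor,\qquad \delta_{j+1}=\delta_j^{5/4},\qquad r_{j+1}=r_j\delta_j^{1/(3k_j)}.
\]
Then $(7/5)^jk_0\leq k_j\leq(3/2)^jk_0$ and $\log(1/\delta_j)=(5/4)^j\sqrt{k_0}$. If $k_0$ is large enough, we get $e^{-k_j}\leq\delta_j\leq k_j^{-C_0}$ for all $j$, and
\[
\sum_j\frac{\log(1/\delta_j)}{3k_j}\leq\frac1{3\sqrt{k_0}}\sum_j\Big(\frac{25}{28}\Big)^j\leq\log\frac43 .
\]
Thus $r_j\geq3/2$ for all $j$, and $\mathsf P(r_0,k_0,\delta_0)$ implies $\mathsf P(r_j,k_j,\delta_j)$ for all $j$.

Let $H$ range over the compact set of real polynomials with $\deg H\leq k_0$ and $|H|_2\leq\delta_0^2$. On $D_{2+1/k_0}$ the field $V_H$ and its derivative are bounded by $2k_0^2\delta_0^2$. For large $k_0$ its flow therefore keeps $\overline{D_2}$ inside $D_{2+1/k_0}$ up to time one, and $\|\Phi^1_H-\id-V_H\|_2\leq\delta_0^3/3$. Put $\eta=\delta_0^3/3$, and choose a finite subset $\mathcal K$ whose time one maps are $\eta$-dense among these $\Phi_H^1$. The hypothesis of the theorem now gives $\mathsf P(r_0,k_0,\delta_0)$.

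Finally, let $H\ne0$ be any real polynomial and put $t_j=\delta_j^2/|H|_2$. For large $j$ there is $h_j\in\PG$ with $\|h_j-\id-t_jV_H\|_1\leq\delta_j^3=o(t_j)$. We conclude by Lemma \ref{lem:euler}.
\end{proof}

\subsection{Doubling the degree}
We begin by writing monomials as brackets of monomials of about half the degree.

\begin{lemma}\label{lem:monomial}
If $1\leq|a|\leq2\ell-2$, there are monomials $P,Q$ of degree at most $\ell$ such that $\{P,Q\}$ is a non-zero integer multiple of $z^a$.
\end{lemma}

\begin{proof}
Write $z^a=\prod_iw_i$ with $w_i=x_i^{p_i}y_i^{q_i}$, and put $d_i=p_i+q_i$. There are $j$ and $e$ with
\[
\lfloor|a|/2\rfloor+1=d_1+\dots+d_{j-1}+e,\qquad 1\leq e\leq d_j+1.
\]
The rectangle $[0,p_j+1]\times[0,q_j+1]$ contains at least two integer points $(\alpha,\beta)$ with $\alpha+\beta=e$. Choose one which is not proportional to $(p_j+1,q_j+1)$, and set
\[
P=x_j^\alpha y_j^\beta\prod_{i<j}w_i,\qquad Q=x_j^{p_j+1-\alpha}y_j^{q_j+1-\beta}\prod_{i>j}w_i.
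\]
Their degrees are $\lfloor|a|/2\rfloor+1$ and $\lceil|a|/2\rceil+1$, and $\{P,Q\}=\pm\big(\alpha(q_j+1)-\beta(p_j+1)\big)z^a$.
\end{proof}

\begin{convention}
Until the end of the proof of Proposition \ref{prop:step}, we fix $r,k,\delta$ as in its statement. The notations $A\lesssim B$ and $A=O(B)$ mean that $|A|\leq k^CB$ for a constant $C$ depending only on $m$. Finitely many such constants occur, and $C_0$ is chosen after all of them. Note that the hypothesis $e^{-k}\le k^{-C_0}$ forces $k$ to be large when $C_0$ is.
\end{convention}

Cauchy's estimates lose only a power of $k$ when the radius decreases by a fixed fraction of $1/k$. Together with Taylor's formula, this gives the following two facts for $1\leq s\leq2$ and $\beta\lesssim\delta^2$.
\begin{enumerate}
\item[(E1)] If $h_i=\id+u_i\in\PG$ are defined on $D_s$ and $\sum_{i=1}^N\|u_i\|_s\leq\beta$, then $h_N\circ\dots\circ h_1$ is defined on $D_{s-1/k}$ and equals $\id+\sum u_i+O(\beta^2)$ there.
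\item[(E2)] If $f=\id+u$ and $h=\id+v$ in $\PG$ are defined on $D_s$ and $\|u\|_s,\|v\|_s\leq\beta$, then $(f\circ h)^{-1}\circ h\circ f$ is defined on $D_{s-1/k}$ and equals $\id+[u,v]+O(\beta^3)$ there.
\end{enumerate}
Indeed, in (E1) a point moves by at most $\beta$ in total, which changes the value of $u_i$ by $O(\beta\|u_i\|_s)$. In (E2) we have $h\circ f-f\circ h=Dv\cdot u-Du\cdot v+O(\beta^3)$, and the derivative of $(f\circ h)^{-1}$ is $\id+O(\beta)$.

\begin{lemma}\label{lem:double}
Let $\ell\leq2k$ and $r-2/k\le s\leq r$. Assume that every real polynomial $H$ with $\deg H\leq\ell$ and $|H|_r\leq\delta^2$ is realized on $D_s$ with error $O(\delta^3)$. Let $\delta^3\leq\beta\leq\delta^2$. Then every real polynomial $R$ with $\deg R\leq2\ell-2$ and $|R|_r\leq\beta$ is realized on $D_{s-2/k}$ with error $O(\beta\delta)$.
\end{lemma}

\begin{proof}
Put $N=\lceil4\beta/\delta^4\rceil$. By Lemma \ref{lem:monomial}, and since $r^2\le4$, each term $c_az^a$ of $R$ can be written as $N\{P,Q\}$, where $P,Q$ are real multiples of monomials of degree at most $\ell$ and $|P|_r,|Q|_r\leq\delta^2$. Realize $P$ and $Q$ by maps $\id+V_P+O(\delta^3)$ and $\id+V_Q+O(\delta^3)$. By (E2), their commutator in the appropriate order is
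\[
\id+N^{-1}V_{c_az^a}+O(\delta^5)\quad\text{on }D_{s-1/k}.
\]
Compose $N$ copies of this map for each of the $O(1)$ terms of $R$. The displacements add up to $O(N\delta^4)=O(\beta)$. By (E1) the composition realizes $R$ on $D_{s-2/k}$ with error $O(N\delta^5+\beta^2)=O(\beta\delta)$.
\end{proof}

\subsection{Correcting the error}
Lemma \ref{lem:double} raises the degree but does not improve the relative error. The improvement comes from realizing the error itself.

\begin{proof}[Proof of Proposition \ref{prop:step}]
Assume $\mathsf P(r,k,\delta)$. Apply Lemma \ref{lem:double} with $\ell=k$, and then again with $\ell=2k-2$. Since $4k-6\geq3k$, we obtain:
\begin{enumerate}
\item[(a)] real polynomials $H$ with $\deg H\leq2k-2$ and $|H|_r\leq\delta^2$ are realized on $D_{r-2/k}$ with error $O(\delta^3)$;
\item[(b)] real polynomials $R$ with $\deg R\leq3k$ and $|R|_r\lesssim\delta^3$ are realized on $D_{r-4/k}$ with error $O(\delta^4)$.
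\end{enumerate}

Put $r'=r\delta^{1/(3k)}$. The bounds on $\delta$ give $1\le r'\leq r-10/k$. Let $H$ be a real polynomial with $\deg H\leq3k/2$ and $|H|_{r'}\leq\delta^{5/2}$. Then
\[
|H|_r\leq(r/r')^{3k/2}\delta^{5/2}=\delta^2 .
\]
By (a) there is $h_1=\id+V_H+u\in\PG$ with $\|u\|_{r-2/k}\lesssim\delta^3$.

We claim that $u$ is nearly Hamiltonian. For $v=V_H+u$, the form $h_1^*\omega_{\rm st}-\omega_{\rm st}$ is the sum of $d\iota_v\omega_{\rm st}=d\iota_u\omega_{\rm st}$ and a term quadratic in $Dv$. As $h_1$ is symplectic, $d\iota_u\omega_{\rm st}=O(\delta^4)$ on $D_{r-3/k}$. The radial homotopy formula of the Poincar\'e lemma, applied to $\iota_u\omega_{\rm st}$, gives a real holomorphic function $R$ with $R(0)=0$ such that
\[
R=O(\delta^3),\qquad u=V_R+O(\delta^4)\qquad\text{on }D_{r-3/k}.
\]
The coefficient of $z^a$ in $R$ is $O\big(\delta^3(r-3/k)^{-|a|}\big)$. Hence the Taylor polynomial $R_0$ of degree $3k$ satisfies $|R_0|_r\lesssim\delta^3$. The ratio $q=r'/(r-3/k)$ satisfies $q\leq1-1/k$ and $q^{3k}\lesssim\delta$, and so
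\[
\|V_R-V_{R_0}\|_{r'}\lesssim\delta^3\sum_{d>3k}(d+1)^mq^d\lesssim\delta^4 .
\]
By (b) there is $h_2=\id-V_{R_0}+O(\delta^4)$ in $\PG$, defined on $D_{r-4/k}$. By (E1),
\[
h_2\circ h_1=\id+V_H+O(\delta^4)\quad\text{on }D_{r'}.
\]
For large $C_0$ this error is at most $\delta^{15/4}$, as required.
\end{proof}

\subsection{A criterion in terms of jets}
We will use Theorem \ref{thm:criterion} in the following form.

\begin{corollary}\label{cor:jets}
Let $(\PG_\eps)$ be a family of pseudogroups and $W$ a polydisc about $0$. Suppose that for every $a\neq0$ there is a real holomorphic function $F_a=z^a+(\text{terms of higher degree})$ on $W$ such that $V_{F_a}$ is a limit field of the family. Then there is a polydisc $D$ about $0$ such that, for each sufficiently small $\eps$, the Hamiltonian field of every real polynomial is a limit field on $D$ of the single pseudogroup $\PG_\eps$.
\end{corollary}

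\begin{proof}
Change coordinates by $z=\lambda w$ with $\lambda>0$. This multiplies $\omega_{\rm st}$ by a constant, so symplectic maps remain symplectic, and the Hamiltonian field of $\lambda^{-|a|}F_a(\lambda w)$ is a limit field. As $\lambda\to0$ this function tends to $w^a$ uniformly on $D_4$. Taking linear combinations, we can fix $\lambda$ such that for each $H\in\mathcal K$ some limit field has time one map within $\eta/2$ of $\Phi^1_H$ on $\overline{D_2}$. For small $\eps$, the pseudogroup $\PG_\eps$ then satisfies the hypothesis of Theorem \ref{thm:criterion} in the coordinate $w$.
\end{proof}

\section{The Torelli group near the trivial representation}\label{sec:torelli}
In this section we are in the real case. We construct small Darboux charts close to the trivial representation and verify the hypothesis of Corollary \ref{cor:jets} for the action of the Torelli group in these charts.

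\subsection{Rescaled Darboux charts}
Let $\mathsf F$ be the free group on standard generators $a_1,b_1,\dots,a_g,b_g$, and let $\zeta=\prod[a_i,b_i]$. We write an element of $H^1(S,\gfr_\C)=\gfr_\C^{2g}$ as a linear map $X\colon c\mapsto X_c$ on $H_1(S)$. The cup product and $\B$ define a linear symplectic form $\omega_0$ on this space. Up to sign, the adjoint action has moment map
\[
\mu_0(X)=\sum_i[X_{a_i},X_{b_i}].
\]

\begin{lemma}\label{lem:base}
There are $P_1,\dots,P_g\in\gfr$ such that any two of them generate $\gfr$, and the centralizers of any three of them are in direct sum.
\end{lemma}

\begin{proof}
Each of these finitely many conditions is Zariski open, so it suffices to satisfy them one at a time in $\gfr_\C$. A simple Lie algebra is generated by two elements \cite{Kur51}. Under a principal $\mathfrak{sl}_2$, the algebra $\gfr_\C$ is a sum of modules $\mathsf{Sym}^{2n}\C^2$ with $n\geq1$ \cite{Kos59}. A non-zero nilpotent element of $\mathfrak{sl}_2$ killing $v\in\C^2\smallsetminus\{0\}$ has kernel $\C v^{2n}$ in such a module. For three pairwise independent vectors $v_i$, the powers $v_i^{2n}$ are linearly independent. So the centralizers of the three corresponding nilpotent elements are in direct sum.
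\end{proof}

Let $p$ be the point with $X_{a_i}=X_{b_i}=P_i$ for all $i$. Then $\mu_0(p)=0$. The stabilizer of $p$ in $\gfr$ is trivial, so $\mu_0$ is a submersion at $p$. Let $\Sigma$ be the complexification of a real affine subspace through $p$ which is complementary to the tangent space of the orbit. Every point near $p$ is uniquely of the form $\Ad_{\exp\xi}X$ with $\xi$ small and $X\in\Sigma$ near $p$. This defines a real holomorphic retraction $\mathsf r$ of a neighborhood of $p$ onto $\Sigma$.

Define $\rho_{\eps,X}\colon\mathsf F\to G_\C$ by sending each generator $c$ to $\exp(\eps X_c)$, and set
\[
\mu_\eps(X)=\eps^{-2}\log\rho_{\eps,X}(\zeta).
\]
By the Baker--Campbell--Hausdorff formula, this equivariant map extends holomorphically to $\eps=0$, with value $\mu_0$. The restriction of $\mu_0$ to $\Sigma$ is still a submersion at $p$. By the implicit function theorem, the manifolds $\Sigma\cap\mu_\eps^{-1}(0)$ are parametrized near $p$ by maps $s_\eps$, defined on a polydisc $W\subset\C^m$, real holomorphic in $(\eps,z)$, and with $s_0(0)=p$. For $\eps>0$ put
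\[
\sigma_\eps(z)=[\rho_{\eps,s_\eps(z)}].
\]

\begin{lemma}\label{lem:chart}
After shrinking $W$ and reparametrizing, we have $s_0^*\omega_0=\omega_{\rm st}$, and for small $\eps>0$ the following holds. The map $\sigma_\eps$ is a local biholomorphism $W\to\X(\pi,G_\C)$, it defines a local diffeomorphism $W\cap\R^m\to\X(\pi,G)$, and $\sigma_\eps^*\omega=\eps^2\omega_{\rm st}$.
\end{lemma}

\begin{proof}
The operators $\mathsf{ad}P_i$ act irreducibly on $\gfr_\C$. Irreducibility is an open condition, so the same holds for the operators $(\Ad_{\exp\eps X_c}-\id)/\eps$ when $(\eps,X)$ is near $(0,p)$. Thus $\sigma_\eps$ takes values in $\X$. It is a local isomorphism, because $X\mapsto\rho_{\eps,X}$ is an equivariant local isomorphism and $\Sigma$ is a slice.

A tangent vector $\dot X$ gives a cocycle $u(\gamma)=\eps\dot X_{[\gamma]}+O(\eps^2)$ which is holomorphic in $\eps$. By \eqref{eq:cup}, the form $\eps^{-2}\sigma_\eps^*\omega$ extends holomorphically to $\eps=0$ with value $s_0^*\omega_0$. This is the form of the symplectic quotient, so it is non-degenerate. Darboux's theorem with an analytic parameter finishes the proof.
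\end{proof}

\subsection{The scaling limit of the Torelli group}
For $u,v,w$ among the classes $a_i,b_i$, consider the invariant cubic
\[
C_{uvw}(X)=\B(X_u,[X_v,X_w]).
\]
Let $\Lie$ be the real Lie algebra generated by these cubics under the Poisson bracket of $\omega_0$.

Mapping classes of $S$ minus a disc act on $\mathsf F$ and fix $\zeta$. For an element $\varphi$ of the Torelli group, the Johnson homomorphism $\tau(\varphi)$ sends $c\in H_1(S)$ to the class of $\varphi(c)c^{-1}$ in $[\mathsf F,\mathsf F]/[\mathsf F,[\mathsf F,\mathsf F]]=\Lambda^2H_1(S)$. Johnson \cite{Joh80} proved that the image of $\tau$ is $\Lambda^3H_1(S,\Z)$. That is, for all $u,v,w$ there is $\varphi=\varphi_{uvw}$ with
\begin{equation}\label{eq:johnson}
\tau(\varphi)(c)=(c\cdot u)\,v\wedge w+(c\cdot v)\,w\wedge u+(c\cdot w)\,u\wedge v .
\end{equation}

\begin{lemma}\label{lem:limit}
After shrinking $W$, there is a family of pseudogroups $\PG_\eps$ such that:
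\begin{enumerate}
\item for each $h\in\PG_\eps$ there is an element $\varphi$ of the Torelli group with $\sigma_\eps\circ h=\varphi\circ\sigma_\eps$, both in $\X(\pi,G_\C)$ and, at real points, in $\X(\pi,G)$;
\item for each $F\in\Lie$, the Hamiltonian field of $F\circ s_0$ is a limit field of $(\PG_\eps)$ on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi=\varphi_{uvw}$, and define $\varphi_\eps(X)$ by $\rho_{\eps,\varphi_\eps(X)}=\rho_{\eps,X}\circ\varphi$. The Baker--Campbell--Hausdorff formula and \eqref{eq:johnson} give
\[
\varphi_\eps(X)_c=X_c+\eps\big((c\cdot u)[X_v,X_w]+(c\cdot v)[X_w,X_u]+(c\cdot w)[X_u,X_v]\big)+O(\eps^2).
\]
By invariance of $\B$, the coefficient of $\eps$ is $\pm V_{C_{uvw}}$. Both $\varphi_\eps$ and $\mathsf r$ preserve $\mu_\eps^{-1}(0)$. So, for small $\eps$, the map
\[
h_\eps=s_\eps^{-1}\circ\mathsf r\circ\varphi_\eps\circ s_\eps
\]
is defined and injective on a fixed smaller polydisc. It is real and induces the action of $\varphi$, so it is symplectic by Lemma \ref{lem:chart}. It has the expansion $\id+\eps V+O(\eps^2)$, where $ds_0(V)=\pm d\mathsf r(V_{C_{uvw}})$. By symplectic reduction, $\pm V$ is the Hamiltonian field of $C_{uvw}\circ s_0$.

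Let $\PG_\eps$ be generated by these finitely many maps. Then (1) holds. Reduction respects Poisson brackets of invariant functions, so (2) follows from Lemma \ref{lem:euler}.
\end{proof}

\subsection{The cubics generate all jets}
For $d\geq1$, let $\Lie_d$ be the space of real homogeneous polynomials $Q$ of degree $d$ such that $F\circ s_0=Q+(\text{terms of higher degree})$ for some $F\in\Lie$.

\begin{proposition}\label{prop:jets}
For every $d\geq1$, the space $\Lie_d$ contains all real homogeneous polynomials of degree $d$.
\end{proposition}

We need a lemma on Lie polynomials.

\begin{lemma}\label{lem:liepoly}
Let $P,P'$ generate $\gfr$. Let $w$ be a germ at $(P,P')$ of an analytic map $\gfr^2\to\gfr$ which is equivariant under elements of $G$ near the identity. Then for every $k$ there is a Lie polynomial without linear terms which has the same $k$-jet as $w$.
\end{lemma}

\begin{proof}
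Take an affine slice through $(P,P')$ complementary to the orbit. The $k$-jet of an equivariant map is determined by its $k$-jet along the slice. Let $J$ be the algebra of $k$-jets of functions on the slice, with $k\ge1$, and let $\mathfrak m$ be its maximal ideal. The jets of Lie polynomials form a subalgebra $\mathfrak s\subset\gfr\otimes J$ which surjects onto $\gfr$.

The image of $\mathfrak s\cap(\gfr\otimes\mathfrak m)$ in $\gfr\otimes\mathfrak m/\mathfrak m^2$ is a $\gfr$-submodule. As $\gfr_\C$ is simple, it has the form $\gfr\otimes N$. Let $(\dot P,\dot P')$ be a tangent vector to the slice which annihilates $N$. A Lie polynomial vanishing at $(P,P')$ then has zero derivative in this direction. Hence $P\mapsto\dot P$, $P'\mapsto\dot P'$ extends to a derivation of $\gfr$. Derivations are inner, so the vector is tangent to the orbit, and thus zero. Therefore $N=\mathfrak m/\mathfrak m^2$.

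Since $[\gfr,\gfr]=\gfr$, taking brackets shows that $\mathfrak s$ contains $\gfr\otimes\mathfrak m^j$ modulo $\gfr\otimes\mathfrak m^{j+1}$ for all $j$. So $\mathfrak s=\gfr\otimes J$. This algebra is perfect, so linear terms are not needed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jets}]
Call $\{a_i,b_i\}$ the $i$-th \emph{handle}, and call $\{u,v\}$ a \emph{split pair} if $u$ and $v$ belong to different handles. Let $T^*$ be the space of real linear forms on $\R^m$. For a split pair, let $E_{uv}\subset T^*$ be the space of differentials at $0$ of the functions $t(X_u,X_v)\circ s_0$, where $t$ is a germ of an invariant analytic function on $\gfr^2$. Put
\[
\Xi=\{\xi\in T^*:\ \xi^d\in\Lie_d\text{ for all }d\geq1\}.
\]
This is a real algebraic subset of $T^*$. Since $d$-th powers span the homogeneous polynomials of degree $d$, it suffices to prove that $\Xi$ has non-empty interior.

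\smallskip
\textbf{The spaces $E_{uv}$ lie in $\Xi$.} As $g\geq3$, there is a handle $\{a,b\}$ containing neither $u$ nor $v$. For an equivariant germ $w$ put $f_w=\B(X_b,w(X_u,X_v))$. The field $V_{f_w}$ moves $X_a$ by $\pm w(X_u,X_v)$ and does not move $X_b$, $X_u$ or $X_v$. Hence
\[
\{f_w,C_{bua}\}=\pm\B\big(X_b,[X_u,w(X_u,X_v)]\big),
\]
and similarly with $v$ in place of $u$. Starting from $C_{buv}$, we find that $f_w\in\Lie$ for all Lie polynomials $w$ without linear terms. By Lemma \ref{lem:liepoly}, every jet at $p$ of any $f_w$ is the jet of an element of $\Lie$.

Since $X_b\ne0$ at $p$, we can choose $w$ with $f_w(p)=1$. Let $\xi\in E_{uv}$ be the differential of $t$, normalized to vanish at $p$. Then $f_{t^dw}\circ s_0=\xi^d+(\text{terms of higher degree})$, and so $\xi\in\Xi$.

\smallskip
\textbf{The spaces $E_{uv}$ span $T^*$.} Let $\dot X$ be a real vector in the image of $ds_0$ at $0$ which is annihilated by all of them. For each split pair, $(\dot X_u,\dot X_v)$ is then tangent to the orbit in $\gfr^2$. So there is a unique $\theta_{uv}\in\gfr$ with
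\[
\dot X_u=[\theta_{uv},X_u],\qquad\dot X_v=[\theta_{uv},X_v],
\]
where $X=p$. If $u,v,w$ lie in three different handles, the differences $\theta_{uv}-\theta_{uw}$, $\theta_{uw}-\theta_{vw}$ and $\theta_{vw}-\theta_{uv}$ centralize $X_u$, $X_w$ and $X_v$ respectively, and their sum is zero. By Lemma \ref{lem:base} they vanish. Any two split pairs are connected by a chain of such triples, so all $\theta_{uv}$ are equal. Thus $\dot X$ is tangent to the orbit of $p$. It is also tangent to $\Sigma$, so $\dot X=0$.

\smallskip
\textbf{The spaces $E_{uv}$ overlap.} For fixed $u$, they all contain the differential of $\B(X_u,X_u)\circ s_0$. This differential is non-zero. Indeed, the Hamiltonian vector of $\B(X_u,X_u)$ at $p$ is non-zero and moves only one handle. It is not tangent to the orbit, because two other handles already generate $\gfr$.

\smallskip
\textbf{Conclusion.} We have $\{\Lie_2,\Lie_d\}\subset\Lie_d$. So $\Lie_2$ is the Lie algebra of a connected group $\Gamma$ of linear symplectic maps of $T^*$ preserving $\Xi$. For $\xi\in\Xi$, the element $\xi^2\in\Lie_2$ acts by $\nu\mapsto2\{\xi,\nu\}\xi$.

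Fix a non-zero vector $\nu_0$ in some $E_{uv}$, and let $Y$ be the span of $\Gamma\nu_0$. As $Y$ is invariant, every $\xi\in\Xi$ lies in $Y$ or in its symplectic orthogonal $Y^\perp$. Since $\Xi$ spans $T^*$, we get $T^*=Y\oplus Y^\perp$. Each $E_{uv}$ is a subspace contained in $Y\cup Y^\perp$, so it lies in one of the two. By the overlaps they all lie in $Y$, and so $Y=T^*$.

Now let $\xi_1,\dots,\xi_m\in\Xi$ be a basis of $T^*$. None of the analytic functions $\gamma\mapsto\{\xi_i,\gamma\nu_0\}$ vanishes identically on $\Gamma$. So there is $\nu\in\Gamma\nu_0$ with $\{\xi_i,\nu\}\neq0$ for all $i$. The tangent space to the orbit at $\nu$ then contains every $\xi_i$. Thus the orbit $\Gamma\nu_0\subset\Xi$ is open.
\end{proof}

\section{Hamiltonian flows as limits of mapping classes}\label{sec:main}
We now combine the two previous sections and derive the consequences for ergodic theory.

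\subsection{The open set \texorpdfstring{$\Omega$}{Omega}}
In the real case we apply Section \ref{sec:torelli} to $G$, and in the complex case we apply it to a compact real form of $G$. By Lemma \ref{lem:limit} and Proposition \ref{prop:jets}, the family $(\PG_\eps)$ satisfies the hypothesis of Corollary \ref{cor:jets}. Fix a small $\eps$, and write $\PG=\PG_\eps$ and $\sigma=\sigma_\eps$. We obtain a polydisc $D$ on which the Hamiltonian field of every real polynomial is a limit field of $\PG$. Shrink $D$ so that $\sigma$ is injective on it, and set
\[
D^*=\begin{cases}D\cap\R^m&\text{in the real case,}\\ D\smallsetminus\R^m&\text{in the complex case,}\end{cases}
\qquad\qquad\Omega=\Mod\cdot\sigma(D^*)\subset\X .
\]
In both cases $D^*$ is connected and $\Omega$ is open.

\begin{theorem}\label{thm:main}
For all $x,y\in\Omega$, every germ of a symplectomorphism $F\colon(\X,x)\to(\X,y)$ is a $C^\infty$ limit of mapping classes on a neighborhood of $x$.
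\end{theorem}

\begin{proof}
We first claim that each point of $D^*$ has a neighborhood in $\C^m$ on which the Hamiltonian fields of all polynomials with coefficients in $\K$ are limit fields of $\PG$. In the real case there is nothing to prove. In the complex case, some coordinate $z_j$ of the point is not real. Take a closed disc around this value which is disjoint from $\R$. By Runge's theorem there are polynomials in $z_j$ converging to $i$ on the disc and to $-i$ on the conjugate disc. After symmetrizing, they have real coefficients. So on a fixed neighborhood of the point every complex polynomial is a uniform limit of real ones, and the claim follows from Lemma \ref{lem:euler}.

After composing $F$ with mapping classes on both sides, we may work in the chart $\sigma$ and assume $x,y\in D^*$. Write $F(x+z)=y+\tilde F(z)$. The maps $\tilde F(tz)/t$ join the linear part of $\tilde F$ to $\tilde F$. The linear symplectic group over $\K$ is connected, and so is $D^*$. Hence there is a piecewise smooth path $F_t$ of symplectic embeddings of a ball around $x$, with $F_0=\id$, $F_1=F$ and $F_t(x)\in D^*$.

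The vector field generating this path at time $t$ is defined on a ball of uniform radius around $F_t(x)$, and it is Hamiltonian there. Subdivide $[0,1]$ and shrink the ball around $x$, so that during each subinterval the motion takes place in a single ball on which these fields are defined and the claim applies. Approximate the Hamiltonians by functions which are piecewise constant in time. Then approximate those by polynomials, in the $C^\infty$ topology, using Weierstrass's theorem or Taylor series. On a fixed neighborhood of $x$, this exhibits $F$ as a $C^\infty$ limit of compositions of flows of limit fields. Each of these flows is a uniform limit of elements of $\PG$ on complex neighborhoods, and hence a $C^\infty$ limit. By Lemma \ref{lem:limit}, the elements of $\PG$ are restrictions of mapping classes.
\end{proof}

\subsection{Invariant measurable tensors}
Limits of mapping classes preserve whatever the mapping class group preserves, even in the measurable category.

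\begin{lemma}\label{lem:tensor}
Let $T$ be a $\Mod$-invariant measurable tensor field on $\Omega$. There is a subset of full measure in $\Omega$ such that, for any two of its points $x,y$, every $\K$-linear symplectic isomorphism $T_x\X\to T_y\X$ carries $T(x)$ to $T(y)$.
\end{lemma}

\begin{proof}
Take the set of points of approximate continuity of $T$. Using Darboux charts, extend the given linear map to a germ of a symplectomorphism $F$, and let $\varphi_n\to F$ as in Theorem \ref{thm:main}. The $\varphi_n$ preserve the measure and converge in $C^1$. By Lusin's theorem, $\varphi_n^*T\to F^*T$ in measure near $x$. So $F^*T=T$ almost everywhere near $x$. Both sides are approximately continuous at $x$, and therefore agree there.
\end{proof}

\begin{corollary}\label{cor:ergodic}
The action of $\Mod$ on $\Omega$ is ergodic, and every orbit in $\Omega$ is dense in $\Omega$.
\end{corollary}

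\begin{proof}
For ergodicity, apply Lemma \ref{lem:tensor} to the characteristic function of an invariant set. Density of orbits follows from Theorem \ref{thm:main}, since any two points are related by a germ of a symplectomorphism.
\end{proof}

\begin{corollary}\label{cor:compact}
Let $G$ be compact and simply connected. Then $\Omega$ has full measure in $\X$. Every invariant measurable differential form on $\X$ agrees almost everywhere with a polynomial in $\omega$ with constant coefficients. Every differential operator on $C^\infty(\X)$ commuting with $\Mod$ is a scalar.
\end{corollary}

\begin{proof}
The action on $\X$ is ergodic by \cite{Gol97,PX02}. So $\Omega$ has full measure, and in particular it is dense. The exterior forms on a real symplectic vector space which are invariant under the symplectic group are the polynomials in the symplectic form. The statement on forms now follows from Lemma \ref{lem:tensor}.

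The principal symbol of an invariant operator of order $d\geq1$ is an invariant field of homogeneous polynomials of degree $d$ on cotangent spaces. The symplectic group is transitive on non-zero covectors, so the symbol vanishes by Lemma \ref{lem:tensor}. The operator is therefore multiplication by an invariant function, which is constant.
\end{proof}

\section{The case of \texorpdfstring{$\SL(2,\C)$}{SL(2,C)}}\label{sec:sl2}
In this section $G=\SL(2,\C)$ and $\B(X,Y)=\tr(XY)$. We determine the closure of $\Omega$ by propagating it along complex twist flows. The space $\X$ of irreducible characters is a smooth irreducible variety of dimension $m=6g-6$ \cite{RBC96}.

A \emph{curve} will mean an essential simple closed curve. For a curve $\gamma$, let $t_\gamma$ be its trace function, $V_\gamma$ the Hamiltonian field of $t_\gamma$, and $\tau_\gamma$ the Dehn twist. Put
\[
E_\gamma=\{\rho\in\X:\ t_\gamma(\rho)\in(-2,2)\}.
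\]
The function $t_\gamma$ is an open map with finitely many critical values. So a dense open subset of $E_\gamma$ is a smooth real hypersurface, and every proper subvariety of $\X$ meets $E_\gamma$ in a nowhere dense subset.

\begin{theorem}\label{thm:julia}
We have
\[
\Jul=\overline{\textstyle\bigcup_\gamma t_\gamma^{-1}([-2,2])}=\overline\Omega,
\]
where $\gamma$ ranges over all curves. There is a $\Mod$-invariant real analytic function on $\Fat$ which is not constant on any non-empty open set.
\end{theorem}

The main step is the following proposition, whose proof does not use the previous sections.

\begin{proposition}\label{prop:spread}
Let $a$ be a non-separating curve and $O\subset\X$ an invariant open set. If $O$ meets $E_a$, then $E_a\subset\overline O$.
\end{proposition}

We recall the description of the flow of $V_\gamma$ from \cite{Gol86}. It is the twist flow along $\gamma$, and it is defined for all complex times. We call its complex orbits \emph{$\gamma$-orbits}. Near a point where $t_\gamma\neq\pm2$, choose an eigenvalue $\lambda$ of $\rho(\gamma)$ holomorphically. This identifies the centralizer of $\rho(\gamma)$ with $\C^*$. The $\gamma$-orbit of $\rho$ consists of the characters $\rho\cdot\zeta$ obtained by regluing along $\gamma$ with $\zeta\in\C^*$, and for a suitable choice of $\lambda$ the twist $\tau_\gamma$ acts on it by $\zeta\mapsto\lambda\zeta$. Every trace function restricts to a Laurent polynomial in $\zeta$. Traces of disjoint curves Poisson commute.

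\begin{proof}[Proof of Theorem \ref{thm:julia} assuming Proposition \ref{prop:spread}]
Let $E$ be the closure of the union of the sets $E_a$ over all non-separating $a$. These curves form a single $\Mod$-orbit. The real points of the chart $\sigma$ are unitary, so $t_a\circ\sigma$ takes a value in $(-2,2)$ on $D\cap\R^m$. The corresponding level set is a complex hypersurface, and hence meets $D^*$. Thus $\Omega$ meets $E_a$. Proposition \ref{prop:spread} gives $E\subset\overline\Omega$, and density of orbits in $\Omega$ gives $\Omega\subset E$. So $\overline\Omega=E$.

Let $\gamma$ be any curve, and let $\beta$ be a non-separating curve crossing it essentially. Near a point of $E_\gamma$ write $t_\beta(\rho\cdot\zeta)=\sum_kc_k(\rho)\zeta^k$. Some $c_k$ with $k\neq0$ is not identically zero. Otherwise $\{t_\gamma,t_\beta\}$ would vanish on all of $\X$, which is false on Teichm\"uller space. The sequence
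\[
t_\beta\circ\tau_\gamma^n=\sum_kc_k\lambda^{nk},\qquad n\ge0,
\]
is bounded at each point of $E_\gamma$. It tends to infinity at the arbitrarily close points where $c_k\neq0$ and $|\lambda|^k>1$. So the traces of non-separating curves are not normal at any point of $E_\gamma$. Outside $E$ they are normal by Montel's theorem. Hence $E_\gamma\subset E\cap\Jul$ for every curve $\gamma$. By Montel's theorem again, the traces of all curves are normal outside $E$, and so $\Jul=E$. Since $t_\gamma$ is open, $t_\gamma^{-1}([-2,2])\subset\overline{E_\gamma}$. This proves the first statement.

Let $\mathcal H$ be the Hilbert space of holomorphic functions on $\Fat$ which are square integrable for the symplectic measure, and let $(f_i)$ be an orthonormal basis. The Bergman function $\sum|f_i|^2$ is real analytic and independent of the basis, hence invariant. If it is constant on a ball, then applying $\partial\bar\partial$ shows that every element of $\mathcal H$ is constant on that ball.

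Choose curves $\gamma_1,\dots,\gamma_m$ whose lengths are local coordinates at some point of Teichm\"uller space. Their traces define a generically finite map $\X\to\C^m$. On $\Fat$ they omit $[-2,2]$, so $t_{\gamma_i}=u_i+u_i^{-1}$ with $u_i$ holomorphic and $|u_i|<1$. The map $(u_1,\dots,u_m)$ has bounded image and, almost everywhere, bounded multiplicity. So
\[
f=du_1\wedge\dots\wedge du_m/\omega^{m/2}
\]
and $u_1f$ belong to $\mathcal H$. They cannot both be constant on a ball, since $f$ is non-zero on a dense set and $u_1$ is nowhere locally constant.
\end{proof}

\begin{corollary}\label{cor:orbit}
The orbit closure of every point of $\Omega$ is $\Jul$. It contains all irreducible unitary characters and the boundary of quasi-Fuchsian space.
\end{corollary}

\begin{proof}
The first statement follows from Corollary \ref{cor:ergodic} and Theorem \ref{thm:julia}. Unitary characters have all traces in $[-2,2]$. By Canary and Hersonsky \cite{CH04}, geometrically finite groups are dense in the boundary of quasi-Fuchsian space. Each of these sends some simple closed curve to a parabolic element.
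\end{proof}

\subsection{Saturating along twist flows}
Fix an invariant open set $O$. For a non-separating curve $a$, let $O_a$ be the closure of the union of the $a$-orbits which lie entirely in $O$. This is a closed subset of $\overline O$, invariant under the complex flow of $V_a$.

\begin{lemma}\label{lem:saturate}
Let $a$ and $b$ be non-separating curves.
\begin{enumerate}
\item We have $O\cap E_a\subset O_a$.
\item If $\rho\in O_a\cap E_b$ and $t_b$ is not constant on the $a$-orbit of $\rho$, then $\rho\in O_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho\in O\cap E_a$, so that $|\lambda(\rho)|=1$. Since $t_a$ is open and $O_a$ is closed, we may assume that $\lambda(\rho)$ is not a root of unity. The set of $\zeta$ in the unit circle with $\rho\cdot\zeta\in O$ is open, non-empty and invariant under an irrational rotation. So it is the whole circle. By compactness there is $\eta>0$ such that $\rho'\cdot\zeta\in O$ whenever $\rho'$ is near $\rho$ and $|\log|\zeta||<\eta$. If moreover $0<|\log|\lambda(\rho')||<\eta$, the translates of this annulus by powers of $\tau_a$ cover the $a$-orbit of $\rho'$. Such $\rho'$ accumulate at $\rho$, which proves (1).

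For (2), let $\rho_n\to\rho$ be points whose $a$-orbits lie in $O$. By Hurwitz's theorem there are complex times $s_n\to0$ with $t_b(\Phi_{t_a}^{s_n}\rho_n)=t_b(\rho)$ for large $n$. These points lie in $O\cap E_b\subset O_b$ and converge to $\rho$.
\end{proof}

The next lemma produces complex twists along curves whose holonomy is loxodromic, so that their own Dehn twists have no recurrence.

\begin{lemma}\label{lem:handle}
Let $a$ and $b$ be curves meeting once, and let $c$ be the boundary of the one-holed torus that they fill.
\begin{enumerate}
\item The interior of $O_a\cap E_a$ in $E_a$ is invariant under the complex flow of $V_c$.
\item If $O_a$ contains $t_a^{-1}(t)$ for one $t\in(-2,2)$, then it contains $E_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=t_a$, $y=t_b$, $\kappa=t_c$ and $w=V_ay=-V_bx$. The product formula (\cite{Gol86}, see also \cite{CFW24}) gives $w=\pm(t_{ab}-xy/2)$. The identity $\kappa=x^2+y^2+t_{ab}^2-xyt_{ab}-2$ then reads
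\begin{equation}\label{eq:w}
w^2=\kappa-2+\tfrac14(x^2-4)(y^2-4).
\end{equation}
Let $M=E_a\cap E_b\cap\{\kappa\notin\R\}$. On $M$ we have $w^2\notin\R$, and in particular $w\neq0$. So $M$ is a real analytic submanifold. Applying Lemma \ref{lem:saturate}(2) in both directions, we get
\[
Z:=M\cap O_a=M\cap O_b .
\]

We record two facts. First, the condition $\kappa\notin\R$ holds on a dense subset of $E_a$, because $dx\wedge d\kappa$ does not vanish identically. Second, if $\rho\in E_a$ and $\kappa(\rho)\notin\R$, then $y$ takes every complex value on the $a$-orbit of $\rho$, so that this orbit meets $M$. Indeed, let $p,q$ be the diagonal entries of $\rho(b)$ in an eigenbasis of $\rho(a)$. Then $y=p\zeta+q\zeta^{-1}$ on the orbit, and $pq\neq0$ because $\kappa-2=(x^2-4)(1-pq)$. The same holds with $a$ and $b$ exchanged.

To prove (1), consider the fields $A=V_a/w$ and $B=-V_b/w$. They satisfy
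\[
Ax=By=0,\qquad Ay=Bx=1,\qquad A\kappa=B\kappa=0 .
\]
Their flows for real time therefore define local flows on $M$. The first preserves $O_a$ and the second preserves $O_b$, so both preserve the closed subset $Z$ of $M$. By the commutator formula, so do the real flows of their iterated brackets.

By \eqref{eq:w}, the field $V_w-V_c/(2w)$ is a combination of $A$ and $B$. Since $[V_a,V_b]=\pm V_w$, we get $[A,B]=\pm V_c/(2w^3)$ modulo $A$ and $B$. Both $[A,B]$ and $V_c$ annihilate $x$ and $y$, so the equality is exact. As $V_c$ commutes with $B$, we obtain
\[
[A,B]=\pm\frac{1}{2w^3}V_c,\qquad [B,[A,B]]=-\frac{3x(y^2-4)}{4w^2}\,[A,B].
\]
These two fields are multiples of $V_c$ by functions which are constant on $c$-orbits. At points of $M$ with $x\neq0$ their ratio is not real. So their real flows generate the complex flow of $V_c$, and this flow preserves $Z\cap\{x\neq0\}$.

Now let $\rho\in O_a\cap E_a$ satisfy $x\neq0$ and $\kappa\notin\R$. Its $a$-orbit meets $Z$, and the flows of $V_a$ and $V_c$ commute. Hence its $c$-orbit lies in $O_a$. The two conditions on $\rho$ hold on a dense subset of $E_a$, the set $O_a$ is closed, and the flow of $V_c$ acts on $E_a$ by homeomorphisms. This proves (1).

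To prove (2), let $\rho\in E_a$ satisfy $\kappa\notin\R$. Move along its $a$-orbit to a point $\rho_1\in M$, and then along the $b$-orbit of $\rho_1$ to a point $\rho_2\in M$ with $x(\rho_2)=t$. Then $\rho_2\in Z\subset O_b$. So $\rho_1\in M\cap O_b=Z\subset O_a$, and so $\rho\in O_a$. Such $\rho$ are dense in $E_a$, which proves (2).
\end{proof}

\subsection{Proof of Proposition \ref{prop:spread}}
Let $\mathcal C$ be the set of curves bounding a one-holed torus that contains $a$. The fields $V_a$ and $V_c$, for $c\in\mathcal C$, are tangent to the fibers of $t_a$. Let $Y\subset\X$ be the Zariski open set where $dt_a\neq0$ and these fields span $\ker dt_a$.

\begin{lemma}\label{lem:fibers}
The set $Y$ is not empty, and all but finitely many fibers of $t_a$ are irreducible.
\end{lemma}

\begin{proof}
We show that $Y$ contains the Fuchsian characters. It suffices to check that, at a point of Teichm\"uller space, the differentials of the lengths $\ell_a$ and $\ell_c$, for $c\in\mathcal C$, span a space $L$ of dimension at least $6g-7$.

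Let $\gamma\neq a$ be a curve disjoint from $a$. It crosses some $c\in\mathcal C$, as one sees by applying powers of a pseudo-Anosov map of $S\smallsetminus a$ to an element of $\mathcal C$. The curves $\tau_\gamma^n(c)$ belong to $\mathcal C$, and $n^{-1}\tau_\gamma^n(c)$ converges to $i(\gamma,c)\gamma$ as a measured lamination. Differentials of length functions depend continuously on the lamination \cite{Ker85}, so $d\ell_\gamma\in L$.

Take a pants decomposition containing $a$. For each pants curve $\gamma\neq a$, choose a curve $\gamma'$ which crosses $\gamma$ and no other pants curve. After applying a high power of $\tau_\gamma$ to $\gamma'$, the derivative of $\ell_{\gamma'}$ along the twist about $\gamma$ is non-zero. In Fenchel--Nielsen coordinates one sees that the $3g-3$ pants curves and the $3g-4$ curves $\gamma'$ have independent length differentials. All of these lie in $L$.

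For the second statement take $a=a_1$. Define $\rho_t$ by $\rho_t(a_1)=\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$ and $\rho_t(b_1)=\id$, and on the other generators by a fixed irreducible representation of the surface group of genus $g-1$. This is a section of $t_a$. The generic fiber of $t_a$ is thus a smooth irreducible variety over $\C(t)$ with a rational point. It is therefore geometrically irreducible, and so all but finitely many fibers are irreducible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spread}]
Let $N$ be the interior of $O_a\cap E_a$ in $E_a$. It is non-empty by Lemma \ref{lem:saturate}(1). By Lemma \ref{lem:handle}(1), it is invariant under the group generated by the complex flows of $V_a$ and of the $V_c$ with $c\in\mathcal C$.

By Lemma \ref{lem:fibers} we can choose $\rho\in N\cap Y$ such that the fiber over $t=t_a(\rho)$ is irreducible. Then $Y_t=Y\cap t_a^{-1}(t)$ is a connected complex manifold, dense in the fiber. By the definition of $Y$, each orbit of our group meets $Y_t$ in an open set. So $Y_t$ lies in a single orbit, and $Y_t\subset N$. As $O_a$ is closed, it contains $t_a^{-1}(t)$. Lemma \ref{lem:handle}(2) now gives $E_a\subset O_a\subset\overline O$.
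\end{proof}

\end{document}
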